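\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[top=25mm, bottom=3cm, left=25mm, right=25mm]{geometry}

\def\Mon{{\mathfrak C}}
\def\M{{\mathcal M}}
\def\Aut{{\rm Aut}}
\def\acl{{\rm acl}}
\def\cl{{\rm cl}}
\def\strok{\!\upharpoonright\!}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theo}{Theorem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assu}[thm]{Assumption}

\title{Regular types of infinite multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The way in which finite sets of parameters cut down the space of conjugates of a type is measured by Newelski's $\M$-rank. We prove that every countable ordinal is the $\M$-rank of a regular type in a small theory. The type can be chosen symmetric, with the theory weakly minimal, or asymmetric. This refutes the $\M$-gap conjecture, both for small superstable theories and for small profinite structures. We also obtain small profinite structures that are not m-normal. By the same method we construct, for every $c\geq 2$ and every prime $p>c$, a small profinite group of exponent $p$ all of whose open subgroups have nilpotency class exactly $c$. This refutes Newelski's conjecture that every small profinite group has an open abelian subgroup.
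\end{abstract}

Regular types enter the classification of countable models through the invariants that they carry. Pillay and Tanovi\'c \cite{PT} defined regularity for global types in an arbitrary theory, and divided regular types into symmetric ones, which have a dimension, and asymmetric ones. Moconja and Tanovi\'c \cite{MT} showed that in the second case a linear order takes the place of the dimension, and determined which orders appear in countable models. These invariants belong to a single type over a named base. But a type may have infinitely many conjugates over a finite set, and then one also needs to know how further parameters cut down the set of conjugates. For small theories, this is what separates the superstable case of Vaught's conjecture from the $\omega$-stable case; see \cite{PTs}. After settling Saffe's conjecture \cite{N90}, Newelski introduced the $\M$-rank \cite{N95} to measure the phenomenon. In this paper we ask about the $\M$-rank what \cite{MT} asks about linear orders: which values occur?

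The natural setting is that of small profinite structures \cite{N02}. Such a structure is a profinite space with a continuous action of a profinite group that has only countably many orbits on finite tuples. The $\M$-rank of an orbit is the foundation rank for passing to a nowhere dense orbit over a larger finite set. Examples of every finite rank, and of rank $\infty$, were given in \cite{N98}. The theory has been guided by two conjectures of Newelski \cite{N98,N01b,N02}.

\medskip\noindent
{\bf The $\M$-gap conjecture.} In a small theory, or a small profinite structure, the $\M$-rank is always finite or $\infty$.

\smallskip\noindent
{\bf The group conjecture.} Every small profinite group has an open abelian subgroup.

\medskip
Newelski proved both under the assumption of m-normality, an analogue of one-basedness \cite{N98,N01b}, and he proved that superstable theories with fewer than $2^{\aleph_0}$ countable models are m-normal \cite{N01a}. Wagner \cite{W} proved the group conjecture for m-stable groups, that is, when all orbits have ordinal rank. Krupi\'nski and Wagner \cite{KW} divided it into steps and related it to rings. Infinite ordinal ranks were known in the wider class of Polish structures \cite{K}, where the acting group need not be compact. We are not aware of an earlier counterexample to either conjecture, or of a small profinite structure that is not m-normal.

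We show that both conjectures are false. An ordinal $\M$-rank in a small profinite structure is necessarily countable, and this turns out to be the only restriction.

\begin{theo}\label{T_rank}
For every countable ordinal $\alpha$ there is a small profinite structure with an open orbit of $\M$-rank $\alpha$. For $\alpha\geq 2$ it can be chosen so that m-normality fails at a point of that orbit.
\end{theo}

The group conjecture fails already for groups of class two. It also fails if `abelian' is replaced by `nilpotent of class at most $c$' for any fixed $c$.

\begin{theo}\label{T_group}
Let $c\geq 2$ and let $p>c$ be a prime. There is a small profinite group of exponent $p$ in which every open subgroup is nilpotent of class exactly $c$.
\end{theo}

Next we return to first-order theories. The $\M$-gap fails for both kinds of regular types, and even for weakly minimal types.

\begin{theo}\label{T_types}
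Let $\alpha$ be a countable ordinal.
\begin{enumerate}[(i)]
\item There is a small weakly minimal theory with a symmetric regular type $\mathfrak p$ such that $\mathfrak p_{\strok\emptyset}$ is isolated and has $\M$-rank $\alpha$.
\item There is a small theory with an asymmetric regular type of $\M$-rank $\alpha$ over $\emptyset$.
\end{enumerate}
\end{theo}

One idea underlies both constructions. We build a tower of finite structures in which each level is a very large cover of the previous one. Every finite configuration in the limit becomes faithfully visible at some level, and from then on any two of its lifts are conjugate under automorphisms of the cover. So its orbit is determined by a countable amount of data. The covers used for Theorem \ref{T_rank} have independent coordinates for the objects of the previous level, a device familiar from the finite covers of Hodkinson and Otto \cite{HO}. Those used for Theorem \ref{T_group} come from coinduced modules, and the argument is a graded form of Shapiro's lemma. The resulting Lie algebras may be viewed as profinite counterparts of Baudisch's $\aleph_0$-categorical graded Lie algebras \cite{B}.

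Our results do not address the $\M$-gap for m-stable structures, nor whether every small profinite group has an open solvable subgroup. They also say nothing about theories with few countable models.

Section \ref{X_prof} contains the definitions. In Section \ref{X_curves} we enlarge a given small structure by a space covered with `curves', and show that the enlargement is small. Its ranks are computed in Section \ref{X_ranks}, which proves Theorem \ref{T_rank}. Section \ref{X_groups}, which is independent of the previous two, proves Theorem \ref{T_group}. Theorem \ref{T_types} is proved in Section \ref{X_types}. The only outside results used in the proofs are three classical facts about Lie algebras, stated in Section \ref{X_groups}.

\bigskip
Parameter sets in profinite structures are always finite. If $a$ is an element of an inverse limit, or a tuple of such elements, then $a_n$ is its image at level $n$. If $G=\varprojlim G_n$ is a group, then $G^{[n]}$ is the kernel of $G\to G_n$. When $G$ acts on a set containing $A$, we write $G(A)$ for the pointwise stabilizer of $A$, and $o(a/A)$ for the orbit of $a$ under $G(A)$. Two sets {\em coincide near $a$} if they have the same intersection with some neighbourhood of $a$. A countable theory is {\em small} if it has countably many complete types over $\emptyset$. Its monster model is denoted by $\Mon$.

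\section{Profinite structures}\label{X_prof}

\begin{defn}
A {\em tower} is a sequence $(W_n,G_n)_{n<\omega}$, where $G_n$ is a finite group acting on a finite non-empty set $W_n$, together with surjections $W_{n+1}\to W_n$ and surjective homomorphisms $G_{n+1}\to G_n$ that are compatible with the actions. Its limit $(W,G)$ is a {\em profinite structure}. The structure is {\em small} if $G$ has countably many orbits on $W^k$ for every $k$. It is a {\em profinite group} if the $W_n$ are groups, the maps between them are homomorphisms, and $G$ acts by automorphisms.
\end{defn}

We do not require the action to be faithful, since replacing $G$ by its image changes no orbit.

\begin{defn}\label{D_rank}
Let $(W,G)$ be a small profinite structure, let $a$ be a tuple from $W$, and let $A\subset W$.
\begin{enumerate}[(i)]
\item The rank $\M(a/A)$, an ordinal or $\infty$, is defined by the usual recursion with the following successor clause: $\M(a/A)\geq\beta+1$ if and only if there is a finite $B\supseteq A$ such that $o(a/B)$ is nowhere dense in $o(a/A)$ and $\M(a/B)\geq\beta$. We write $\M(a)$ for $\M(a/\emptyset)$, and also call it the rank of the orbit of $a$.
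\item The structure is {\em m-normal} if for all $a$ and $A$ there is a clopen $U\ni a$ such that $U\cap o(a/A)$ has only finitely many conjugates under $G(a)$.
\end{enumerate}
\end{defn}

\begin{rmk}\label{R_basic}
(i) Orbits are closed. Let $A\subseteq B$. Since $G(B)$ is transitive on $o(a/B)$, this orbit is either open or nowhere dense in $o(a/A)$. It is open exactly when the two orbits coincide near $a$.

\smallskip
(ii) Let $K'$ be an open subgroup of a closed subgroup $K$ of $G$. Every $K$-orbit on $W^k$ is a finite union of $K'$-orbits, and these are relatively open.

\smallskip
(iii) If $A\subseteq B$ then $\M(a/B)\leq\M(a/A)$. If $o(a/A)$ is finite then $\M(a/A)=0$.

\smallskip
(iv) The ordinal values of $\M$ form an initial segment of the ordinals. By smallness there are countably many of them, so each is countable.
\end{rmk}

We will need to put countably many structures side by side.

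\begin{lem}\label{L_sum}
Let $(Z^i,H^i)$, $i<\omega$, be small profinite structures. Let $Z=\bigsqcup_i Z^i\cup\{*\}$ be the one-point compactification of their disjoint union, and let $H=\prod_iH^i$. Then $(Z,H)$ is a small profinite structure, given by a tower in which $Z_0$ is a point and $H_0$ is trivial. The point $*$ has rank $0$, and each point of $Z^i$ has the same rank in $Z$ as in $Z^i$.
\end{lem}
\begin{proof}
Put $Z_n=\{*\}\sqcup\bigsqcup_{i<n}Z^i_n$ and $H_n=\prod_{i<n}H^i_n$. The map $Z_{n+1}\to Z_n$ sends $*$ and all of $Z^n_{n+1}$ to $*$, and is the given projection on the other summands. A finite tuple meets finitely many summands, and $H$ acts on them independently. So $(Z,H)$ is small, and $o(z/A)=o(z/A\cap Z^i)$ for $z\in Z^i$. The statement about ranks follows by induction.
\end{proof}

\section{Curves}\label{X_curves}

\begin{assu}\label{A_Z}
In this section and the next, $(Z,H)$ is a small profinite structure, given by a tower in which $Z_0$ is a point and $H_0$ is trivial. We fix a non-empty closed $H$-invariant set $O\subseteq Z$. Its image in $Z_n$ is denoted by $O_n$, and the image of $z\in O_{n+1}$ in $O_n$ is denoted by $\bar z$.
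\end{assu}

We will construct a space $X$ and a family $Y$ of embeddings of $O$ into $X$, called curves. Two distinct curves will have finite intersection. By induction on $n$ we define:
\begin{itemize}
\item a finite group $G_n$ with a surjective homomorphism $\rho_n:G_n\to H_n$, through which it acts on $Z_n$;
\item a finite set $X_n$ with an action of $G_n$;
\item a non-empty set $Y_n$ of injections $O_n\to X_n$, invariant under the action $y\mapsto g\circ y\circ g^{-1}$ of $G_n$.
\end{itemize}
At level $0$ the group is trivial, and $X_0$ and $Y_0$ are singletons.

Suppose that level $n$ has been defined. Let $V_n$ be the vector space over $\mathbb F_2$ with basis $\{e_{y,z}\mid y\in Y_n,\ z\in O_{n+1}\}$, and put $X_{n+1}=X_n\times V_n$. For $y\in Y_n$ and an arbitrary function $v:O_n\to V_n$, define $y^v:O_{n+1}\to X_{n+1}$ by
\[
y^v(z)=\big(y(\bar z),\ v(\bar z)+e_{y,z}\big).
\]
This map is injective, and it determines both $y$ and $v$. Let $Y_{n+1}$ be the set of all the maps $y^v$. The projections to level $n$ are $(\xi,s)\mapsto\xi$ and $y^v\mapsto y$.

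Two groups act on the new level. The first is the fibre product $K_n=G_n\times_{H_n}H_{n+1}$. It acts on $X_n$, $Y_n$ and $Z_{n+1}$. Hence it acts on $V_n$, by $k\,e_{y,z}=e_{ky,kz}$, and diagonally on $X_{n+1}$. It preserves $Y_{n+1}$, because
\[
k\circ y^v\circ k^{-1}=(ky)^{\,k\circ v\circ k^{-1}}.
\]
The second is the additive group $T_n$ of all functions $t:X_n\to V_n$. It acts trivially on $Z_{n+1}$, and on $X_{n+1}$ by $t(\xi,s)=(\xi,s+t(\xi))$. It too preserves $Y_{n+1}$, because it sends $y^v$ to $y^{\,v+t\circ y}$. The group $K_n$ acts on $T_n$ by $t\mapsto k\circ t\circ k^{-1}$, and we put
\[
G_{n+1}=T_n\rtimes K_n.
\]
The homomorphisms $G_{n+1}\to G_n$ and $\rho_{n+1}:G_{n+1}\to H_{n+1}$ are obtained from the two projections of $K_n$. This finishes the inductive step.

Let $X$, $Y$, $G$ and $\rho:G\to H$ be the limits, and put $W=X\sqcup Y\sqcup Z$. Then $(W,G)$ is a profinite structure. Each $y\in Y$ is a homeomorphism of $O$ onto a closed subset of $X$, and $(gy)(gz)=g(y(z))$ for all $g\in G$ and $z\in O$. We say that $x$ {\em lies on} $y$ if $x\in y(O)$, and use the same words at finite levels. By compactness, $x$ lies on $y$ if and only if $x_n$ lies on $y_n$ for all $n$.

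\begin{rmk}\label{R_lift}
Every $G_{n+1}$ maps onto $G_n\times_{H_n}H_{n+1}$. Therefore, whenever $\gamma\in G_n$ and $h\in H$ satisfy $\rho_n(\gamma)=h_n$, there is $g\in G$ with $g_n=\gamma$ and $\rho(g)=h$.
\end{rmk}

\begin{lem}\label{L_meet}
Let $y,y'\in Y$.
\begin{enumerate}[(i)]
\item $y(O)$ is nowhere dense in $X$.
\item If $y_n\neq y'_n$, then above each point of $X_n$ there is at most one point of $X_{n+1}$ lying on both $y_{n+1}$ and $y'_{n+1}$.
\item If $y\neq y'$, then $y(O)\cap y'(O)$ is finite. For all large $n$ it maps onto $y_n(O_n)\cap y'_n(O_n)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We have $|V_n|>|O_{n+1}|$. So above every point of $X_n$ there is a point of $X_{n+1}$ that is not on $y_{n+1}$.

\smallskip
(ii) Write $y_{n+1}=(y_n)^v$ and $y'_{n+1}=(y'_n)^{v'}$, and fix $\xi=y_n(u)=y'_n(u')$. Here $u$ and $u'$ are determined by $\xi$. A common point above $\xi$ comes from $z,z'\in O_{n+1}$ such that
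\[
e_{y_n,z}-e_{y'_n,z'}=v'(u')-v(u).
\]
Since $y_n\neq y'_n$, this equation determines $z$ and $z'$.

\smallskip
(iii) By (ii), the maps between the finite sets $y_n(O_n)\cap y'_n(O_n)$ are eventually injective, and hence eventually bijective. The limit of these sets is $y(O)\cap y'(O)$.
\end{proof}

\begin{defn}
A finite set $A\subset W$ is {\em saturated} if it satisfies:
\begin{enumerate}[(C1)]
\item every point lying on two distinct curves from $A$ belongs to $A$;
\item if $y\in A\cap Y$, $z\in O$ and $y(z)\in A$, then $z\in A$.
\end{enumerate}
A saturated set $A$ is {\em $n$-separated} if, in addition:
\begin{enumerate}[(S1)]
\item the projection of $A$ to level $n$ is injective;
\item if $x\in A\cap X$, $y\in A\cap Y$ and $x_n$ lies on $y_n$, then $x$ lies on $y$;
\item if $y,y'\in A\cap Y$ are distinct, then every point lying on both $y_n$ and $y'_n$ is of the form $x_n$ with $x\in A\cap X$.
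\end{enumerate}
\end{defn}

These properties are invariant under $G$.

\begin{lem}\label{L_closure}
\begin{enumerate}[(i)]
\item Every finite $B\subset W$ is contained in a least saturated set $\cl(B)$, and $G(\cl(B))$ is open in $G(B)$. The sets $B$ and $\cl(B)$ contain the same curves. If $E\subset Z$ is finite, then $\cl(B\cup E)=\cl(B)\cup E$.
\item Every saturated set is $n$-separated for some $n$.
\item An $n$-separated set is $m$-separated for all $m\geq n$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) First add to $B$ the points required by (C1). There are finitely many by Lemma \ref{L_meet}(iii). Then add the finitely many elements of $O$ required by (C2). The resulting set is saturated, and adding elements of $Z$ keeps it saturated. It is finite and $G(B)$-invariant, so its pointwise stabilizer is open in $G(B)$.

\smallskip
(ii) Conditions (S1) and (S2) hold for all large $n$. So does (S3), by Lemma \ref{L_meet}(iii) and (C1).

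\smallskip
(iii) Conditions (S1) and (S2) clearly pass from $n$ to $n+1$. For (S3), let $\xi$ lie on $y_{n+1}$ and $y'_{n+1}$. Its image at level $n$ is $x_n$ for some $x\in A$, and by (S2) the point $x$ lies on $y$ and $y'$. We have $y_n\neq y'_n$ by (S1), so Lemma \ref{L_meet}(ii) gives $\xi=x_{n+1}$.
\end{proof}

The next proposition is the main property of the construction.

\begin{prop}\label{P_conj}
Let $a$ and $a'$ enumerate $n$-separated sets, and suppose that $a_n=a'_n$. Suppose that $h\in H^{[n]}$ maps the $Z$-coordinates of $a$ to the corresponding coordinates of $a'$. Then there is $g\in G^{[n]}$ such that $\rho(g)=h$ and $ga=a'$.
\end{prop}
\begin{proof}
By Remark \ref{R_lift}, $h$ lifts to an element of $G^{[n]}$. After applying it to $a$, we may assume that $h=1$, so that $a$ and $a'$ have the same $Z$-coordinates.

We {\em claim} that if $m\geq n$ and $a_m=a'_m$, then $t\,a_{m+1}=a'_{m+1}$ for some $t\in T_m$. This suffices. Indeed, $t$ lifts to an element of $G^{[m]}\cap\ker\rho$, and we may apply this element to $a$ and continue at level $m+1$. The successive products converge to the required $g$.

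To prove the claim, we list the conditions on $t$. Primes denote corresponding coordinates of $a'$.
\begin{enumerate}[(a)]
\item For each $X$-coordinate $x$, write $x_{m+1}=(x_m,s)$ and $x'_{m+1}=(x_m,s')$. We need $t(x_m)=s'-s$.
\item For each $Y$-coordinate $y$, write $y_{m+1}=(y_m)^v$ and $y'_{m+1}=(y_m)^{v'}$. We need $t(y_m(u))=v'(u)-v(u)$ for all $u\in O_m$.
\end{enumerate}
Since $t$ may be any function on $X_m$, it is enough to check that conditions at the same point of $X_m$ agree. Both tuples are $m$-separated by Lemma \ref{L_closure}(iii). By (S1), distinct conditions of kind (a) concern distinct points. As $y_m$ is injective, so do the conditions of kind (b) that come from one curve.

Suppose that $x_m=y_m(u)$. By (S2) and (C2), $x=y(z)$ for a $Z$-coordinate $z$ of $a$, and $z_m=u$. In the same way $x'=y'(\tilde z)$ for a $Z$-coordinate $\tilde z$ of $a'$ with $\tilde z_m=u$. The two tuples have the same $Z$-coordinates, so $\tilde z=z$ by (S1). Therefore
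\[
s=v(u)+e_{y_m,z_{m+1}}\qquad\mbox{and}\qquad s'=v'(u)+e_{y_m,z_{m+1}},
\]
and conditions (a) and (b) agree at $x_m$.

Finally, suppose that two distinct curves impose conditions at one point. By (S3) that point is $x_m$ for an $X$-coordinate $x$. By the previous paragraph, both conditions agree with the one imposed by $x$. This proves the claim.
\end{proof}

\begin{cor}\label{C_small}
$(W,G)$ is small. Moreover, $G^{[n]}$ is transitive on every fibre of $X\to X_n$. In particular, $X$ is an open orbit.
\end{cor}
\begin{proof}
By Lemma \ref{L_closure}, the coordinates of any tuple are among those of a tuple $a$ that enumerates an $n$-separated set, for some $n$. By Proposition \ref{P_conj}, the orbit of $a$ is determined by $n$, by $a_n$, and by the $H^{[n]}$-orbit of the tuple of its $Z$-coordinates. Since $(Z,H)$ is small and $H^{[n]}$ is open in $H$, there are countably many possibilities.

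For the second statement, apply the proposition to singletons from $X$, which are $n$-separated for every $n$. The last statement follows because $X_0$ is a point.
\end{proof}

\section{Realizing ranks}\label{X_ranks}

We keep the notation of Section \ref{X_curves}. Orbits and ranks computed in $(Z,H)$ carry the subscript $Z$, and the others are computed in $(W,G)$. For a finite $B\subset W$ put $B^*=\cl(B)\cap Z$. We first show that the new parameters do not change ranks in $Z$.

\begin{lem}\label{L_old}
Let $z\in Z$ and let $B\subset W$ be finite. Then $o(z/B)$ and $o_Z(z/B^*)$ coincide near $z$, and $\M(z/B)=\M_Z(z/B^*)$.
\end{lem}
\begin{proof}
Let $A=\cl(B)$, and choose $n$ such that $A$ is $n$-separated. Apply Proposition \ref{P_conj} with $a=a'$ enumerating $A$. We get
\[
H(B^*)\cap H^{[n]}\ \subseteq\ \rho(G(A))\ \subseteq\ H(B^*).
\]
So $\rho(G(A))$ is open in $H(B^*)$. Also $G(A)$ is open in $G(B)$. By Remark \ref{R_basic}(ii), $o(z/A)$ is open both in $o_Z(z/B^*)$ and in $o(z/B)$. This proves the first assertion.

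Now let $C\supseteq B$ be finite. By the first assertion and Remark \ref{R_basic}(i), $o(z/C)$ is nowhere dense in $o(z/B)$ if and only if $o_Z(z/C^*)$ is nowhere dense in $o_Z(z/B^*)$. By Lemma \ref{L_closure}(i), the sets $C^*$ with $C\supseteq B$ are exactly the finite subsets of $Z$ containing $B^*$. An induction on $\beta$, for all $B$ simultaneously, now shows that $\M(z/B)\geq\beta$ if and only if $\M_Z(z/B^*)\geq\beta$.
\end{proof}

\begin{lem}\label{L_cases}
Let $x\in X$ and let $B\subset W$ be finite.
\begin{enumerate}[(i)]
\item If $x=y(z)$ for some $y\in B\cap Y$ and $z\in O$, then $o(x/B)$ is nowhere dense in $X$ and $\M(x/B)=\M_Z(z/B^*)$.
\item If $x$ lies on no curve from $B$, then either $x\in B$ or $o(x/B)$ is open in $X$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The orbit is contained in $y(O)$, which is nowhere dense by Lemma \ref{L_meet}(i). For every $C\supseteq B$, the homeomorphism $y$ maps $o(z/C)$ onto $o(x/C)$. Hence $\M(x/B)=\M(z/B)$, and Lemma \ref{L_old} applies.

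\smallskip
(ii) Suppose that $x\notin B$, and let $A=\cl(B)$. Then $x\notin A$, and $A\cup\{x\}$ is saturated. Choose $n$ such that $A\cup\{x\}$ is $n$-separated. By (S2), $x_n$ does not lie on $y_n$ for any curve $y\in A$. It follows that $A\cup\{x'\}$ is $n$-separated for every $x'\in X$ with $x'_n=x_n$. By Proposition \ref{P_conj}, all such $x'$ belong to $o(x/A)$. Thus $o(x/B)$ contains a neighbourhood of $x$, and so it is open.
\end{proof}

\begin{prop}\label{P_rank}
For every $x\in X$ we have $\M(x)=\sup\{\M_Z(z)+1\mid z\in O\}$.
\end{prop}
\begin{proof}
Recall that $o(x/\emptyset)=X$. Suppose that $o(x/B)$ is nowhere dense in $X$. By Lemma \ref{L_cases}, either $\M(x/B)=0$, or $\M(x/B)=\M_Z(z/B^*)\leq\M_Z(z)$ for some $z\in O$. As $O$ is non-empty, this gives the inequality $\leq$.

Conversely, let $z\in O$ and $y\in Y$. We have $\{y\}^*=\emptyset$. By Lemma \ref{L_cases}(i), $o(y(z)/y)$ is nowhere dense in $X$ and $\M(y(z)/y)=\M_Z(z)$. So $\M(y(z))\geq\M_Z(z)+1$. All points of $X$ are conjugate, so the same bound holds for $x$.
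\end{proof}

\begin{prop}\label{P_normal}
Suppose that some $z\in O$ has an infinite $H$-orbit. Let $y\in Y$ and $x=y(z)$. Then for every clopen $U\ni x$, the set $S=U\cap o(x/y)$ has infinitely many conjugates under $G(x)$.
\end{prop}
\begin{proof}
The orbit of $z$ is infinite, compact and homogeneous, so it has no isolated points. By Lemma \ref{L_old} it coincides near $z$ with $o(z/y)$. Hence $S$ is an infinite subset of $y(O)$. Distinct curves have finite intersection, so $gy\neq g'y$ implies $gS\neq g'S$. It therefore suffices to show that $y$ has infinitely many conjugates under $G(x)$.

Let $m$ be so large that $|O_m|\geq2$. Choose $t\in T_m$ which vanishes at $x_m$ but not at some other point lying on $y_m$, and lift it to $g'\in G^{[m]}$. Then $g'$ fixes $x_{m+1}$ and $y_m$, but moves $y_{m+1}$. By Corollary \ref{C_small} there is $g''\in G^{[m+1]}$ with $g''g'x=x$. The curve $g''g'y$ is a $G(x)$-conjugate of $y$ which agrees with $y$ at level $m$ but not at level $m+1$. Different values of $m$ give different curves.
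\end{proof}

\noindent{\em Proof of Theorem \ref{T_rank}.} \ We argue by induction on $\alpha$. For $\alpha=0$ take a single point. For $\alpha>0$ choose ordinals $\beta_i<\alpha$, $i<\omega$, not necessarily distinct, such that $\alpha=\sup_i(\beta_i+1)$. By induction there are small structures $(Z^i,H^i)$ with orbits $O^i$ of rank $\beta_i$. Let $(Z,H)$ be given by Lemma \ref{L_sum}, and put $O=\bigcup_iO^i\cup\{*\}$. This set is closed and $H$-invariant, so Assumption \ref{A_Z} holds.

The resulting structure $(W,G)$ is small by Corollary \ref{C_small}, and its open orbit $X$ has rank $\alpha$ by Proposition \ref{P_rank}. If $\alpha\geq2$, then some $\beta_i$ is positive, so $O^i$ is infinite. By Proposition \ref{P_normal}, m-normality then fails at a point of $X$. \qed

\section{Groups}\label{X_groups}

We first construct a small profinite Lie algebra, and then turn it into a group.

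\begin{assu}
We fix $c\geq2$ and a prime $p>c$. By a {\em graded algebra} we mean a finite Lie algebra $L=L(1)\oplus\dots\oplus L(c)$ over $\mathbb F_p$ such that $[L(i),L(j)]\subseteq L(i+j)$, where $L(i)=0$ for $i>c$. Subalgebras and maps are always graded.
\end{assu}

Let $U_L$ be the universal enveloping algebra of $L$. It is graded, with finite-dimensional components $U_L(i)$ for $i\geq0$. We put $U_L(i)=0$ for $i<0$. We use the following classical facts. For the first two see \cite[Sections 7.3 and 7.7]{We}, and for the third see \cite[Chapter 10]{Kh}.

\begin{enumerate}[(F1)]
\item (Poincar\'e--Birkhoff--Witt) If $B$ is a subalgebra of $L$, then $U_L$ is a free right $U_B$-module. If $0\neq x\in L$, then all powers of $x$ in $U_L$ are non-zero.
\item (Chevalley--Eilenberg) The sequence $U_B\otimes\bigwedge^2B\to U_B\otimes B\to U_B$ is exact, where the maps are
\[
u\otimes(b\wedge b')\mapsto ub\otimes b'-ub'\otimes b-u\otimes[b,b']\qquad\mbox{and}\qquad u\otimes b\mapsto ub.
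\]
\item (Lazard) The Baker--Campbell--Hausdorff formula turns a Lie algebra over $\mathbb F_p$ of nilpotency class less than $p$ into a group with the same underlying set. This group has the same nilpotency class, and its exponent divides $p$. Homomorphisms of Lie algebras are homomorphisms of the corresponding groups.
\end{enumerate}

Given a graded algebra $L$, define $N_L=N_L(1)\oplus\dots\oplus N_L(c)$, where $N_L(i)$ is the dual space of $U_L(c-i)$. For $x\in L(j)$ and $f\in N_L(i)$ define $x\cdot f\in N_L(i+j)$ by
\[
(x\cdot f)(u)=f(ux),
\]
with $x\cdot f=0$ if $i+j>c$. Since $(x\cdot(x'\cdot f))(u)=f(uxx')$, this makes $N_L$ a graded $L$-module. Let $L^+=L\ltimes N_L$ be the graded algebra with the bracket
\[
[(x,f),(x',f')]=([x,x'],\ x\cdot f'-x'\cdot f).
\]
An automorphism of $L$ acts on $U_L$ and hence on $N_L$, so it lifts to an automorphism of $L^+$ that preserves $N_L$.

Let $B$ be a subalgebra of $L$. A {\em derivation} on $B$ is a graded linear map $\delta:B\to N_L$ such that $\delta[b,b']=b\cdot\delta b'-b'\cdot\delta b$. The subalgebras of $L^+$ that project isomorphically onto $B$ are exactly the graphs of derivations on $B$.

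\begin{lem}\label{L_der}
Every derivation on a subalgebra $B$ of $L$ extends to a derivation on $L$.
\end{lem}
\begin{proof}
Let $\delta$ be a derivation on $B$. Tensor the sequence in (F2) with $U_L$ over $U_B$. By (F1) we obtain an exact sequence of graded spaces
\[
U_L\otimes{\textstyle\bigwedge^2}B\longrightarrow U_L\otimes B\longrightarrow U_L.
\]
On the degree $c$ component of the middle term, consider the linear functional
\[
u\otimes b\mapsto(\delta b)(u)\qquad\big(b\in B(j),\ u\in U_L(c-j)\big).
\]
It vanishes on the image of the first map, because
\[
(\delta b')(ub)-(\delta b)(ub')-(\delta[b,b'])(u)=\big(b\cdot\delta b'-b'\cdot\delta b-\delta[b,b']\big)(u)=0.
\]
By exactness it induces a functional on a subspace of $U_L(c)$. Extend that functional to a functional $\lambda$ on all of $U_L(c)$. Then $\lambda(ub)=(\delta b)(u)$ for all $u$ and $b$ as above.

For $x\in L(j)$ define $\hat\delta x\in N_L(j)$ by $(\hat\delta x)(u)=\lambda(ux)$. The map $\hat\delta$ extends $\delta$. It is a derivation, since
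\[
(\hat\delta[x,x'])(u)=\lambda(uxx')-\lambda(ux'x)=(x\cdot\hat\delta x'-x'\cdot\hat\delta x)(u).\qedhere
\]
\end{proof}

\begin{cor}\label{C_sections}
Suppose that two subalgebras of $L^+$ project isomorphically onto the same subalgebra of $L$. Then some automorphism of $L^+$ that induces the identity on $L$ maps the first onto the second.
\end{cor}
\begin{proof}
The subalgebras are the graphs of derivations $\delta$ and $\delta'$. Extend $\delta'-\delta$ to a derivation $\hat\delta$ on $L$. The required automorphism is $(x,f)\mapsto(x,f+\hat\delta x)$.
\end{proof}

Now let $L_0$ be one-dimensional and concentrated in degree $1$, and put $L_{n+1}=L_n^+$. Let $P=\varprojlim L_n$, a graded Lie algebra of class at most $c$, and let $I_n$ be the kernel of $P\to L_n$. Let $G$ be the group of all graded automorphisms of $P$ that preserve every $I_n$. It is the limit of its images in the finite groups $\Aut(L_n)$, so $(P,G)$ is a profinite structure.

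\begin{prop}\label{P_Lsmall}
$(P,G)$ is small.
\end{prop}
\begin{proof}
For a finite tuple $a$ from $P$, let $B_a$ be the subalgebra generated by the homogeneous components of its coordinates. It is a finitely generated nilpotent Lie algebra over $\mathbb F_p$, so it is finite. Hence $B_a\cap I_n=0$ for some $n$. We show that if $a'_n=a_n$ and also $B_{a'}\cap I_n=0$, then $a$ and $a'$ are conjugate. The proposition follows, since there are only countably many pairs $(n,a_n)$.

Suppose that $m\geq n$ and $a_m=a'_m$. Then $B_a$ and $B_{a'}$ project isomorphically onto the same subalgebra of $L_m$. Apply Corollary \ref{C_sections} to their images in $L_{m+1}$. We get an automorphism of $L_{m+1}$ which induces the identity on $L_m$ and maps the first image onto the second. It necessarily sends $a_{m+1}$ to $a'_{m+1}$. Lifting it successively to $L_{m+2},L_{m+3},\dots$ gives an element $g\in G^{[m]}$.

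Replace $a$ by $ga$. We still have $B_a\cap I_n=0$, and now $a_{m+1}=a'_{m+1}$, so the argument can be repeated. The successive products converge to an element of $G$ that maps the original tuple to $a'$.
\end{proof}

\begin{lem}\label{L_class}
For every $n$, the Lie algebra $I_n/I_{n+2}$ has nilpotency class exactly $c$.
\end{lem}
\begin{proof}
The class is at most $c$ because of the grading. Since $L_n(1)\neq0$, (F1) gives $U_{L_n}(c-1)\neq0$. So there is a non-zero $x\in N_{L_n}(1)\subseteq L_{n+1}(1)$. By (F1) again, $x^{c-1}\neq0$ in $U_{L_{n+1}}(c-1)$. Choose $f\in N_{L_{n+1}}(1)$ with $f(x^{c-1})\neq0$.

The elements $(x,0)$ and $(0,f)$ of $L_{n+2}$ both project to $0$ in $L_n$. Bracketing $(0,f)$ with $(x,0)$ a total of $c-1$ times gives the element of $N_{L_{n+1}}(c)$ whose value at $1$ is $f(x^{c-1})$. This element is non-zero.
\end{proof}

\noindent{\em Proof of Theorem \ref{T_group}.} \ By (F3), every $L_n$ is a group of exponent $p$ and class at most $c$, the projections are group homomorphisms, and $G$ acts by group automorphisms. The underlying space and the orbits have not changed, so $(P,G)$ is a small profinite group by Proposition \ref{P_Lsmall}. An open subgroup of $P$ contains some $I_n$. By Lemma \ref{L_class} and (F3), the quotient group $I_n/I_{n+2}$ has class $c$. So the open subgroup has class exactly $c$. \qed

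\begin{rmk}
For $c=2$ all products of three elements vanish, so the bracket is associative. Thus $(P,G)$ is also a small profinite ring in which no open subring has zero multiplication.
\end{rmk}

\section{Regular types}\label{X_types}

We recall the definitions from \cite{PT,MT}. A non-algebraic global type $\mathfrak p$ is {\em regular over $A$} if it is $A$-invariant and, whenever $B\supseteq A$ and $b$ realizes $\mathfrak p_{\strok A}$ but not $\mathfrak p_{\strok B}$, we have $\mathfrak p_{\strok B}\vdash\mathfrak p_{\strok Bb}$. It is {\em regular} if it is regular over some small set. It is {\em symmetric} if it commutes with itself, and {\em asymmetric} otherwise.

Let $\mathfrak p$ be a global type definable over $\acl^{eq}(\emptyset)$. For a finite $A\subset\Mon$, let $o(\mathfrak p/A)$ be its orbit under $\Aut(\Mon/A)$, with the Stone topology. Define $\M(\mathfrak p/A)$ by the recursion of Definition \ref{D_rank}. In a stable theory, $o(\mathfrak p/A)$ is the set of global non-forking extensions of $\mathfrak p_{\strok A}$, and $\M(\mathfrak p/A)$ is the $\M$-rank of $\mathfrak p_{\strok A}$ in the sense of \cite{N95}.

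\begin{assu}
In this section $(W,G)$ is an arbitrary small profinite structure.
\end{assu}

Consider the countable language with a $k$-ary symbol $R_\Omega$ for all $n$ and $k$ and every $G$-orbit $\Omega\subseteq W_n^k$. A map $\pi:M\to W$ makes a set $M$ into a structure: $R_\Omega(a)$ holds if and only if $\pi(a)_n\in\Omega$. We define two complete theories.
\begin{itemize}
\item $T$ is the theory of such a structure in which all fibres of $\pi$ are infinite.
\item $T^<$ is the theory of such a structure, expanded by a dense linear order without endpoints in which all fibres of $\pi$ are dense.
\end{itemize}
In both theories, the relation $\pi(x)_n=\pi(y)_n$ is a $\emptyset$-definable equivalence relation $E_n$ with finitely many classes.

\begin{lem}\label{L_QE}
$T$ and $T^<$ are small and eliminate quantifiers. In each of them the relations $R_\Omega$ on $\Mon$ are induced by a surjection $\pi:\Mon\to W$. Two finite tuples have the same type if and only if their $\pi$-images are $G$-conjugate and they satisfy the same equalities (and, in $T^<$, the same order relations).
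\end{lem}
\begin{proof}
Let $M$ be a model of either theory. For every $n$, the finite set $M/E_n$, with the relations of level at most $n$, is isomorphic to $W_n$. By K\"onig's lemma these isomorphisms can be chosen compatibly. This gives a map $\pi:M\to W$ that induces the relations $R_\Omega$. If $M$ is $\aleph_1$-saturated, then all fibres of $\pi$ are infinite, and in the ordered case they are dense.

Since $G$ is compact, two tuples satisfy the same relations $R_\Omega$ if and only if their images are $G$-conjugate. Suppose that tuples from two $\aleph_1$-saturated models have the same quantifier-free type. After composing one of the maps $\pi$ with an element of $G$, their images are equal. Any further element of one model can then be matched by an element of the corresponding fibre in the other, in the right position with respect to the first tuple. So we have a back-and-forth system. This proves quantifier elimination and the description of types. Smallness follows from the smallness of $(W,G)$.
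\end{proof}

For $w\in W$, let $\mathfrak p_w$ be the global type saying that $\pi(x)=w$ and $x\notin\Mon$ in the case of $T$, and that $\pi(x)=w$ and $x>\Mon$ in the case of $T^<$. By quantifier elimination it is complete, and it is definable over the $E_n$-classes corresponding to $w$. These classes belong to $\acl^{eq}(\emptyset)$.

\begin{prop}\label{P_types}
\begin{enumerate}[(i)]
\item $\M(\mathfrak p_w/A)=\M(w/\pi(A))$ for all $w\in W$ and all finite $A\subset\Mon$.
\item Every $\mathfrak p_w$ is regular. It is symmetric in $T$ and asymmetric in $T^<$.
\item $T$ is weakly minimal.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The map $w\mapsto\mathfrak p_w$ is a homeomorphism onto its image. Let $\sigma\in\Aut(\Mon/A)$. It induces a permutation of each $W_n$ that preserves all orbits on tuples. Applying this to a tuple that enumerates $W_n$, we see that the permutation comes from $G_n$. By compactness there is $g\in G$ with $\pi\circ\sigma=g\circ\pi$. This $g$ fixes $\pi(A)$ pointwise, and $\sigma\mathfrak p_w=\mathfrak p_{gw}$.

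Conversely, let $w'\in o(w/\pi(A))$. Choose $b,b'\notin A$ with $\pi(b)=w$ and $\pi(b')=w'$. In the ordered case choose them above $A$. They have the same type over $A$ by Lemma \ref{L_QE}, and an automorphism over $A$ that maps $b$ to $b'$ maps $\mathfrak p_w$ to $\mathfrak p_{w'}$.

Thus $o(\mathfrak p_w/A)$ corresponds to $o(w/\pi(A))$. Since $\pi$ is surjective, the two recursions defining the ranks agree.

\smallskip
(ii) Fix $a$ with $\pi(a)=w$. The condition $\pi(x)=w$ is expressed by the formulas $E_n(x,a)$, so $\mathfrak p_w$ is invariant over $a$. Let $B\ni a$, and let $b$ realize the restriction of $\mathfrak p_w$ to $a$ but not its restriction to $B$. In $T$ this means that $b\in B$, and there is nothing to prove. In $T^<$ it means that $b\leq d$ for some $d\in B$. Then the restriction to $B$ implies $\pi(x)=w$ and $x>Bb$, so it implies the restriction to $Bb$. Hence $\mathfrak p_w$ is regular over $a$.

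In $T$, interchanging two distinct elements of a fibre of $\pi$ is an automorphism, so $\mathfrak p_w$ is symmetric. In $T^<$ its Morley sequences are strictly increasing, so it is asymmetric.

\smallskip
(iii) In $T$, every non-algebraic global $1$-type is of the form $\mathfrak p_w$, so there are at most $2^{\aleph_0}$ of them.
\end{proof}

\noindent{\em Proof of Theorem \ref{T_types}.} \ Let $(W,G)$ be given by Theorem \ref{T_rank}, and let $w$ belong to its open orbit of rank $\alpha$. By Lemma \ref{L_QE} and Proposition \ref{P_types}, the theories $T$ and $T^<$ are small, $T$ is weakly minimal, and in each of them $\mathfrak p_w$ is a regular type of the required kind with $\M(\mathfrak p_w/\emptyset)=\alpha$. The orbit of $w$ is clopen, so it is the preimage of an orbit at a finite level. The corresponding unary relation isolates the restriction of $\mathfrak p_w$ to $\emptyset$. \qed

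\medskip
The construction also applies to the group $P$ of Theorem \ref{T_group}. The multiplication on each of its levels is $G$-invariant, and hence $\emptyset$-definable in $T$. So a small weakly minimal theory can have an inverse limit of finite $\emptyset$-definable groups that has no open abelian subgroup. By \cite{N01a}, this is impossible in a superstable theory with fewer than $2^{\aleph_0}$ countable models.

\begin{thebibliography}{99}

\bibitem{B} A. Baudisch, Free amalgamation and automorphism groups, {\em J. Symbolic Logic} 81 (2016), 936--947.

\bibitem{HO} I. Hodkinson and M. Otto, Finite conformal hypergraph covers and Gaifman cliques in finite structures, {\em Bull. Symbolic Logic} 9 (2003), 387--405.

\bibitem{Kh} E. I. Khukhro, {\em $p$-Automorphisms of Finite $p$-Groups}, Cambridge University Press, 1998.

\bibitem{K} K. Krupi\'nski, Some model theory of Polish structures, {\em Trans. Amer. Math. Soc.} 362 (2010), 3499--3533.

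\bibitem{KW} K. Krupi\'nski and F. O. Wagner, Small profinite groups and rings, {\em J. Algebra} 306 (2006), 494--506.

\bibitem{MT} S. Moconja and P. Tanovi\'c, Asymmetric regular types, {\em Ann. Pure Appl. Logic} 166 (2015), 93--120.

\bibitem{N90} L. Newelski, A proof of Saffe's conjecture, {\em Fund. Math.} 134 (1990), 143--155.

\bibitem{N95} L. Newelski, $\M$-rank and meager types, {\em Fund. Math.} 146 (1995), 121--139.

\bibitem{N98} L. Newelski, $\M$-gap conjecture and m-normal theories, {\em Israel J. Math.} 106 (1998), 285--311.

\bibitem{N01a} L. Newelski, m-normal theories, {\em Fund. Math.} 170 (2001), 141--163.

\bibitem{N01b} L. Newelski, Small profinite groups, {\em J. Symbolic Logic} 66 (2001), 859--872.

\bibitem{N02} L. Newelski, Small profinite structures, {\em Trans. Amer. Math. Soc.} 354 (2002), 925--943.

\bibitem{PT} A. Pillay and P. Tanovi\'c, Generic stability, regularity, and quasiminimality, arXiv:0912.1115.

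\bibitem{PTs} A. Pillay and P. Tanovi\'c, The number of countable models of first-order theories, arXiv:2508.06854.

\bibitem{W} F. O. Wagner, Small profinite m-stable groups, {\em Fund. Math.} 176 (2003), 181--191.

\bibitem{We} C. A. Weibel, {\em An Introduction to Homological Algebra}, Cambridge University Press, 1994.

\end{thebibliography}

\end{document}
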